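\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\f}[1]{\mathbf{#1}}
\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\dist}{dist}

\title{The anisotropic local law for arbitrary population covariance}
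\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the anisotropic local law for the sample covariance matrix $Q=TXX^*T^*$ with no assumption on the deterministic matrix $T$. Its dimensions, its norm and its singular values are arbitrary, and the result holds throughout the spectrum, including cusps, irregular edges, outliers and the hard edge. Up to factors $N^\epsilon$, where $N$ is the sample size, the error bound and the spectral scale are optimal. The columns of $X$ are independent, centred and isotropic, and we require only that their quadratic forms concentrate, which is essentially necessary. In the same generality we prove the averaged local law, exact separation and rigidity of the eigenvalues, and delocalization of the eigenvectors. The proof is a martingale argument that reveals the columns one at a time.
\end{abstract}

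\section{Introduction}

\subsection{Local laws}
A local law states that the resolvent of a random matrix at $z=E+\ii\eta$ is almost deterministic as soon as a window of width $\eta$ around $E$ holds many eigenvalues. An \emph{averaged} law concerns the trace of the resolvent, and locates the eigenvalues. An \emph{anisotropic} law concerns its matrix elements between arbitrary deterministic vectors, and also describes the eigenvectors. The usual proofs derive an approximate self-consistent equation and then invert it. They therefore need the equation to be stable, and this leads to assumptions on the shape of the spectrum. We show that for sample covariance matrices no such assumption is needed.

\subsection{Sample covariance matrices}
Let $Q=TXX^*T^*$, where $X$ has $N$ independent columns and $\Sigma=TT^*=\E Q$ is $M\times M$. The spectrum of $Q$ is described by the deformed Marchenko--Pastur law $\varrho$ \cite{MP}. Knowles and Yin \cite[Theorem 3.6]{KY} proved the anisotropic local law for $X$ with independent entries, under the following hypotheses.
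\begin{itemize}
\item[(a)] All dimensions are comparable to $N$.
\item[(b)] $\Sigma$ is bounded, and a fixed fraction of its eigenvalues is bounded below.
\item[(c)] $|z|$ is of order one.
\item[(d)] $\varrho$ is regular: its edges are well separated and of square-root type, and its density is bounded below in the bulk.
\end{itemize}
Fan, Ma, Paquette and Wang \cite{FMPW} replaced independence within the columns by concentration of quadratic forms and a condition on cumulants. Ma and Misiakiewicz \cite{MM} recently removed the condition on cumulants. Both works keep (a)--(d) in the local regime. These hypotheses exclude, for example, covariances with power-law spectrum, diverging spikes, and neighbourhoods of outliers, cusps and small gaps.

Some of (a)--(d) have been relaxed in special cases. For $\Sigma=I$, polynomially related dimensions are treated in \cite{BEKYY} and the hard edge in \cite{CMS}. Perturbations of $\Sigma=I$ of bounded rank are treated in \cite{BKYY}. The local law of \cite{Alt} for variance profiles allows cusps when $\Sigma$ is diagonal and well conditioned. An optimal law at cusps for correlated Hermitian matrices is proved in \cite{EHR}, under a fullness condition that the linearization of $Q$ does not satisfy. Dimension-free estimates are proved in \cite{CM,MS} for negative real $z$, that is, outside the spectrum.

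\subsection{Outline of results}
We remove all of (a)--(d). Theorem \ref{thm:main} is an anisotropic local law whose constants do not depend on $M$ or $\Sigma$. The error is measured in a norm that depends on $z$ and, under (a)--(d), is equivalent to the one in \cite{KY}. Theorem \ref{thm:count} says that the eigenvalue counting function is within $N^\epsilon$ of its deterministic counterpart everywhere, and equals it in the gaps. The latter statement is the exact separation of Bai and Silverstein \cite{BS}, now for every $\Sigma$ and down to the fluctuation scale. Theorem \ref{thm:rig} and Corollary \ref{cor:deloc} give rigidity for all nontrivial eigenvalues and delocalization for their eigenvectors.

Our hypothesis on $X$ covers the model of \cite{KY}. For well-conditioned $\Sigma$ it is equivalent to that of \cite{MM}. For nearly singular $\Sigma$ the hypothesis of \cite{MM} is weaker, because it is imposed on the columns of $TX$ and not of $X$, and that case of their theorem is not contained in ours. The stronger hypothesis is needed for our conclusion; see Remark \ref{rem:sharp}.

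\subsection{Overview of the proof}
We interpolate between the deterministic approximation and the resolvent in $N$ steps. At time $k$ the first $k$ columns are present, and the others are replaced by a scalar shift. The shift is chosen so that the resolvent is nearly a martingale. Adding the columns one by one goes back to \cite{MP}, and an interpolation of this kind, with random shifts, was used by Cheng and Montanari \cite{CM} for $z<0$. Our task is to run it inside the spectrum and down to the optimal scale.

For most of the time the shift has a sizeable imaginary part, and the Ward identity together with Gr\"onwall's inequality closes the estimates. This is a discrete version of the method of characteristics \cite{HL,vSW}. That the method avoids stability analysis, even at cusps, was exploited in \cite{EHR}. In contrast to the zigzag proofs of \cite{EHR,MM}, our flow adds no Gaussian component, so no comparison step is needed.

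Near the final time the imaginary part of the shift vanishes, and for general $\Sigma$ the Ward identity no longer suffices. We stop slightly early and obtain a sharp bound on the Hilbert--Schmidt norm of the resolvent by removing single columns. We then finish with a short-time estimate that uses no imaginary part at all. Since this estimate also applies on the real axis, iterating it shows that no eigenvalue crosses a gap. Koebe's quarter theorem takes the place of an analysis of the edges of $\varrho$.

\subsection*{Conventions}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. We set $\av A=N^{-1}\tr A$, whatever the size of $A$, and $\im A=(A-A^*)/2\ii$. Always $z=E+\ii\eta$. The constants $c,C$ are universal unless stated otherwise.

An event holds \emph{with high probability} if, for each $D>0$, it has probability at least $1-N^{-D}$ once $N\ge N_0$. We write $\xi\prec\zeta$ if $|\xi|\le N^\epsilon\zeta$ with high probability for each $\epsilon>0$. The threshold $N_0$ may depend only on $D$, on fixed exponents such as $\epsilon$ and $\tau$, and on the constants in \eqref{qf}. Thus all statements are uniform in $M$, $\Sigma$, $z$ and deterministic vectors. We assume throughout that $N$ is large.

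\section{Model}

\subsection{Definition of the model}
Let $X$ be a real or complex $M\times N$ matrix with columns $\f y_\mu=N^{-1/2}\f x_\mu$, where $M\ge1$ is arbitrary. The following is our only assumption, and it is in force throughout.

\begin{assumption}\label{ass}
The vectors $\f x_1,\dots,\f x_N$ are independent, with $\E\f x_\mu=0$ and $\E\f x_\mu\f x_\mu^*=I$. For all $p\ge2$ and $\delta>0$ there is a constant $C_{p,\delta}$ such that, for all $\mu$ and all deterministic $A\in\C^{M\times M}$,
\begin{equation}\label{qf}
\|\f x_\mu^*A\f x_\mu-\tr A\|_{L^p}\le C_{p,\delta}N^\delta\|A\|_2 .
\end{equation}
\end{assumption}

The bound \eqref{qf} holds for every $M$ if the entries of $\f x_\mu$ are independent with uniformly bounded moments \cite[Lemma B.26]{BSbook}. See \cite{FMPW,MM} for examples with dependent entries.

Let $\Sigma$ be any positive definite $M\times M$ matrix, with eigenvalues $\sigma_i$, and let $Q=\Sigma^{1/2}XX^*\Sigma^{1/2}$. This covers $TXX^*T^*$ for every rectangular $T\neq0$. Indeed, write $T=U\Sigma^{1/2}V^*$ with isometries $U,V$ and $\Sigma>0$; then $V^*X$ again satisfies Assumption \ref{ass}.

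We denote by $\lambda_1\ge\dots\ge\lambda_N\ge0$ the eigenvalues of $X^*\Sigma X$ and by $\f r_j$ its orthonormal eigenvectors. For $j\le M\wedge N$ we write $\Sigma^{1/2}X\f r_j=\sqrt{\lambda_j}\,\f l_j$, where $\f l_j$ is a unit eigenvector of $Q$. We set $m_N(z)=N^{-1}\sum_j(\lambda_j-z)^{-1}$.

\subsection{Asymptotic eigenvalue density}
Define
\[
P(\omega)=-(\Sigma^{-1}+\omega)^{-1},\qquad f(\omega)=-\frac1\omega-\av{P(\omega)} .
\]
We use the following standard facts; see \cite{MP,SC} and \cite[Lemmas 2.2 and A.1]{KY}. For $z\in\C_+$ the equation $f(m)=z$ has a unique solution $m=m(z)\in\C_+$. It is the Stieltjes transform of a compactly supported probability measure $\varrho$ on $[0,\infty)$. This measure has no atom in $(0,\infty)$, and $N\varrho((0,\infty))=M\wedge N$.

By analytic continuation, $f(m(z))=z$ on $\C\setminus\supp\varrho$. Hence $m$ is injective there, and omits the poles $0$ and $-\sigma_i^{-1}$ of $f$. For $z\notin\supp\varrho$ with $\eta\ge0$ we set
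\[
\Psi(z)=\biggl(\frac1N\int\frac{\varrho(\dd x)}{|x-z|^2}\biggr)^{1/2},\qquad
\cN(z)=N\eta\im m(z),\qquad \theta(z)=\frac{|m(z)|^2}{N\Psi(z)^2}.
\]
For $\eta>0$ we have $\Psi^2=\im m/(N\eta)$, so that
\begin{equation}\label{ids}
\cN=(N\eta\Psi)^2,\qquad \im m=\cN^{1/2}\Psi,\qquad 1-\theta=\frac{|m|^2}{N}\|P(m)\|_2^2 .
\end{equation}
The last identity is the imaginary part of $f(m)=z$. All three extend to $\eta=0$ by continuity.

The quantity $\cN(z)=N\int\eta^2|x-z|^{-2}\varrho(\dd x)$ is a smoothed count of the eigenvalues expected within distance $\eta$ of $E$. It is nondecreasing in $\eta$ and tends to $N$. For $E>0$ and $\tau\in(0,1)$ we define the scale $\eta_\tau(E)$ by
\[
\cN(E+\ii\eta_\tau(E))=N^\tau .
\]
If $\im m(E+\ii\eta)\asymp\eta^a$ on the relevant scales, then $\eta_\tau(E)\asymp N^{(\tau-1)/(1+a)}$. As $\tau\to0$ this gives the familiar scales $N^{-1}$ in the bulk, $N^{-2/3}$ at a soft edge, $N^{-3/4}$ at a cusp, $N^{-2}$ at a hard edge and $N^{-1/2}$ at an outlier.

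The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:log}
For $z\in\C_+$ we have, with principal logarithms,
\begin{equation}\label{logpot}
N\int\log(x-z)\,\varrho(\dd x)=\sum_i\log(1+m\sigma_i)-N\log m+Nm\av{P(m)} .
\end{equation}
For real $E\notin\supp\varrho$ we have
\begin{equation}\label{integer}
N\varrho((-\infty,E))=N\f 1(m(E)<0)-\#\{i:1+m(E)\sigma_i<0\}\in\mathbb Z .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:supp}
Let $K\ge1$. If $I=[E-\ell,E+\ell]\subset\supp\varrho$ and $N\varrho(I)\le K$, then $\cN(E+\ii\ell)\le CK^3$.
\end{lemma}

For $i\le M\wedge N$, the classical location $\gamma_i>0$ is defined by $N\varrho((\gamma_i,\infty))=i-1/2$. It is unique by \eqref{integer}.

\section{Results}

\subsection{Basic definitions}
Following \cite{KY}, we set
\[
G(z)=\begin{pmatrix}-\Sigma^{-1}&X\\X^*&-z\end{pmatrix}^{-1},\qquad
\Pi(z)=\begin{pmatrix}P(m(z))&0\\0&m(z)I_N\end{pmatrix}.
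\]
By Schur's formula, the diagonal blocks of $G$ are $z\Sigma^{1/2}(Q-z)^{-1}\Sigma^{1/2}$ and $(X^*\Sigma X-z)^{-1}$, and
\begin{equation}\label{spec}
G(z)=\begin{pmatrix}-\Sigma&0\\0&0\end{pmatrix}+\sum_{j=1}^N\frac{\f u_j\f u_j^*}{\lambda_j-z},\qquad \f u_j=\binom{\Sigma X\f r_j}{\f r_j}.
\end{equation}
For $\f v=(\f v',\f v'')\in\C^M\oplus\C^N$ we introduce the norm
\[
|\f v|_z^2=\bigl|\Sigma(1+m(z)\Sigma)^{-1}\f v'\bigr|^2+|\f v''|^2 ,
\]
which satisfies $\im\f v^*\Pi\f v=|\f v|_z^2\im m$. For $\tau\in(0,1)$ the spectral domain is
\[
\f D_\tau=\bigl\{z\notin\supp\varrho:\ \eta\ge0,\ \ N^2\Psi(z)^2\dist(z,\supp\varrho)^2\ge N^\tau\bigr\}.
\]
It contains every $z$ with $\cN(z)\ge N^\tau$. Away from $\supp\varrho$ it reaches the real axis.

\subsection{The local law}

\begin{theorem}[Anisotropic local law]\label{thm:main}
Fix $\tau\in(0,1)$. Uniformly in $M$, $\Sigma$, $z\in\f D_\tau$ and deterministic $\f v,\f w\in\C^{M+N}$,
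\begin{equation}\label{main}
\f v^*\bigl(G(z)-\Pi(z)\bigr)\f w\prec\Psi(z)\,|\f v|_z|\f w|_z .
\end{equation}
For $\f v,\f w\in\C^N$ we have the sharper bound
\begin{equation}\label{mainN}
\f v^*\bigl((X^*\Sigma X-z)^{-1}-m(z)\bigr)\f w\prec\sqrt{1-\theta(z)}\,\Psi(z)\,|\f v||\f w| .
\end{equation}
\end{theorem}

The rest of the upper half-plane is covered by monotonicity.

\begin{corollary}\label{cor:below}
Fix $\tau\in(0,1)$. Let $z\in\C_+$ satisfy $\cN(z)<N^\tau$, and let $z_*=E+\ii\eta_*$ satisfy $\cN(z_*)=N^\tau$. Then
$\f v^*(G(z)-\Pi(z))\f w\prec N^\tau(N\eta)^{-1}|\f v|_{z_*}|\f w|_{z_*}$.
\end{corollary}

Under (a)--(d), the numbers $|1+m\sigma_i|$ and $\im m/\eta$ are bounded below \cite[Lemmas 4.10, A.4, A.6, A.8]{KY}. Hence $\eta_*\le1$, and both $|\f v|_z$ and $|\f v|_{z_*}$ are bounded by a multiple of $|\Sigma\f v'|+|\f v''|$. As $\tau$ is arbitrary, we recover the anisotropic law of \cite[Theorem 3.6]{KY}, whose error is $\Psi+(N\eta)^{-1}$.

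\begin{remark}[Sharpness]\label{rem:sharp}
(i) The error in \eqref{main} is attained for every spectrum of $\Sigma$ with $M\ge2$. Let $X$ be Gaussian, $\Sigma$ diagonal, $\cN(z)\ge N^\tau$ and $i\neq j\le M$. Let $G^{(j)}$ be defined like $G$ with the index $j$ removed. Then $G_{ij}/G_{jj}=-\sum_\mu G^{(j)}_{i\mu}\overline{X_{j\mu}}$. Given the other rows of $X$, this is a centred Gaussian variable of variance $\im G^{(j)}_{ii}/(N\eta)$. We have $G_{ii}^{(j)}=G_{ii}-G_{ij}G_{ji}/G_{jj}$ and $|\Pi_{jj}|\le1/\im m$. So by \eqref{main}, with high probability the variance is $(1+o(1))\Psi^2|\Pi_{ii}|^2$ and $G_{jj}=(1+o(1))\Pi_{jj}$. Thus $|G_{ij}|$ is of order $\Psi|\Pi_{ii}||\Pi_{jj}|$.

(ii) Concentration of quadratic forms is necessary. In \eqref{mainN}, take $\f v=\f w$ to be the $\mu$-th coordinate vector, and let $z\to\ii\infty$ at fixed $N$. After multiplication by $N|z|^2$ the bound becomes $\f x_\mu^*\Sigma\f x_\mu-\tr\Sigma\prec\|\Sigma\|_2$. This holds for all $\Sigma>0$, and hence by linearity for all matrices. So the theorem implies the high-probability form of \eqref{qf}.
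\end{remark}

\subsection{Eigenvalues and eigenvectors}

\begin{theorem}[Averaged law and exact separation]\label{thm:count}
Let $\Delta(E)=\#\{j:\lambda_j>E\}-N\varrho((E,\infty))$.
\begin{itemize}
\item[(i)] We have $\sup_{E\in\R}|\Delta(E)|\prec1$ and $\sup_{z\in\C_+}N\eta\,|m_N(z)-m(z)|\prec1$.
\item[(ii)] Fix $\tau\in(0,1)$. For each real $E\in\f D_\tau$ we have $\Delta(E)=0$ with high probability.
\end{itemize}
\end{theorem}

Applying (ii) at two points of the same gap shows that no eigenvalue lies between them.

\begin{theorem}[Eigenvalue rigidity]\label{thm:rig}
Fix $\tau\in(0,1)$. With high probability, $|\lambda_i-\gamma_i|\le\eta_\tau(\gamma_i)$ for all $i\le M\wedge N$.
\end{theorem}

\begin{corollary}[Delocalization]\label{cor:deloc}
Fix $\tau\in(0,1)$ and set $z_i=\gamma_i+\ii\eta_\tau(\gamma_i)$. For $i\le M\wedge N$ and deterministic $\f w\in\C^N$, $\f v\in\C^M$,
\[
|\f w^*\f r_i|^2\prec\frac{|\f w|^2}{N},\qquad
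\lambda_i|\f v^*\f l_i|^2\prec\frac{N^\tau}{N}\bigl|\Sigma^{1/2}(1+m(z_i)\Sigma)^{-1}\f v\bigr|^2 .
\]
\end{corollary}

\subsection{Outline of the paper}
Section \ref{sec:tools} defines the interpolation and computes one step of it. Section \ref{sec:prop} propagates estimates over short and long times. Section \ref{sec:local} proves \eqref{main} for $\cN(z)\ge N^\tau$, and deduces Corollary \ref{cor:below} and Theorem \ref{thm:count} (i). Section \ref{sec:out} proves exact separation and completes the proof of Theorem \ref{thm:main}. Section \ref{sec:rig} treats rigidity and delocalization.

\section{Basic tools}\label{sec:tools}

From now on $\varphi=N^\epsilon$, where $\epsilon>0$ is fixed and arbitrarily small. Let $\mathcal F_k=\sigma(\f y_1,\dots,\f y_k)$ and $\E_k=\E[\,\cdot\,|\mathcal F_k]$. We use the Ward identity in the form
\begin{equation}\label{ward}
\im(A^{-1})=-(A^{-1})^*(\im A)A^{-1}=-A^{-1}(\im A)(A^{-1})^* .
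\end{equation}

\subsection{Large deviations}
If $A$ is independent of $\f y_\mu$, then with high probability
\begin{equation}\label{ld}
|\f y_\mu^*A\f y_\mu-\av A|\le\varphi N^{-1}\|A\|_2,\qquad |A\f y_\mu|\le\varphi N^{-1/2}\|A\|_2 .
\end{equation}
The second bound, in which $A$ may be rectangular, follows from \eqref{qf} for $A^*A$. Both bounds also hold in $L^p$ conditionally on $A$, with $\varphi$ replaced by $C_{p,\delta}N^\delta$.

Let $\mathcal M_l$ be $\mathcal F_{l+1}$-measurable with values in a Hilbert space, and let $\E_l\mathcal M_l=0$. We say that $\mathcal M_l$ has \emph{size} $c_l$, a deterministic number, if $\|\mathcal M_l\|_{L^p}\le C_{p,\delta}N^\delta c_l$ for all $p,\delta$. In that case, with high probability,
\begin{equation}\label{mart}
\Bigl\|\sum_{k_0\le l<k}\mathcal M_l\Bigr\|\le\varphi\Bigl(\sum_{k_0\le l<k}c_l^2\Bigr)^{1/2}\qquad\text{for all }0\le k_0<k\le N .
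\end{equation}
This follows from Burkholder's square function inequality, whose constant in a Hilbert space depends only on $p$ \cite{Bur}, and the inequalities of Minkowski and Markov.

Often $\mathcal M_l$ is defined, and its size is controlled, only on an $\mathcal F_l$-measurable event. We then apply \eqref{mart} to $\mathcal M_l$ times the indicator of that event. In the inductions below, a sum is used only when all of its indicators equal one.

\subsection{The interpolation}
We call $(z,\omega)$ \emph{admissible} if $\im z\ge0$, $\im\omega\ge0$, the quantities
\[
P=P(\omega),\qquad b=-\frac1{z+\av P}
\]
are finite, and $\im b\le\im\omega$. Note that
\begin{equation}\label{imb}
\im b=|b|^2(\eta+\im\av P)\ge|b|^2\im\av P\ge0 .
\end{equation}
Let $X_k=(\f y_1,\dots,\f y_k)$. For $0\le k\le N$ define
\[
\zeta_k=\omega-\frac kNb,\qquad
H_k=\begin{pmatrix}-\Sigma^{-1}-\zeta_k&X_k&0\\X_k^*&-zI_k&0\\0&0&b^{-1}I_{N-k}\end{pmatrix},\qquad G_k=H_k^{-1}.
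\]
Then $\im H_k\le0$. The main example is $\omega=m(z)$, for which $b=m(z)$, $G_0=\Pi(z)$ and $G_N=G(z)$.

Let $J$ be the projection onto $\C^M$, and let $\f e_1,\dots,\f e_N$ be the standard basis of $\C^N$. We regard both spaces as subspaces of $\C^{M+N}$. Let $R_k=JG_kJ$ be the upper left block of $G_k$, and set
\[
D_k=b\av{R_k-P},\qquad \psi_k=\frac{|b|}N\|R_k\|_2,\qquad a_k=\frac{|b|}N\|R_k\|\le\psi_k .
\]

\begin{definition}
The time $k$ is \emph{$n$-good} if $H_k$ is invertible, $\psi_k\le n^{-1/2}$ and $|D_k|\le n^{-1/2}$.
\end{definition}

This event is $\mathcal F_k$-measurable. For invertible $H$ with $\im H\le0$, let $\cL(H)$ be the sum of the logarithms of the eigenvalues of $H$, with arguments in $[-\pi,0]$. On such matrices $\cL$ is continuous, and $\exp\cL(H)=\det H$.

\subsection{One step}
Let $k<N$ be $n$-good, where $n\ge\varphi^4$. Abbreviate $\f y=\f y_{k+1}$ and $\f e=\f e_{k+1}$. We first change the shift, by setting $\widetilde H=H_k+bJ/N$. Since $a_k\le1/2$, the inverse $\widetilde G$ exists and
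\begin{equation}\label{shift}
J\widetilde G=(1+bR_k/N)^{-1}JG_k,\qquad \widetilde GJ=G_kJ(1+bR_k/N)^{-1}.
\end{equation}
The factor $(1+bR_k/N)^{-1}$ has norm at most $(1-a_k)^{-1}\le2$. With $\widetilde R=J\widetilde GJ$, define
\begin{align*}
\xi_k&=b(\f y^*\widetilde R\f y-\av P),& Z_k&=b(\f y^*\widetilde R\f y-\av{\widetilde R}),& B_k&=(\widetilde G\f y-\f e)(\f y^*\widetilde G-\f e^*),\\
\alpha_k&=\frac{b^2}N\av{\widetilde R^2},& W_k&=\frac{b^2}N(\f y^*\widetilde R^2\f y-\av{\widetilde R^2}),& Y_k&=W_k+\alpha_kZ_k .
\end{align*}
Then $|\alpha_k|\le(1-a_k)^{-2}\psi_k^2$. By \eqref{ld}, $Z_k$ is a martingale difference of size $Cn^{-1/2}$. On the event $a_k\le a$, with $a$ deterministic, $Y_k$ is a martingale difference of size $C(a+n^{-1})n^{-1/2}$.

\begin{lemma}\label{lem:step}
Let $n\ge\varphi^4$. With high probability, if $k<N$ is $n$-good then $H_{k+1}$ is invertible and
\begin{align}
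\xi_k&=D_k+Z_k+O(n^{-1}),\qquad |\xi_k|\le3\varphi n^{-1/2},\label{xi}\\
G_{k+1}-G_k&=b(B_k-\E_kB_k)+\frac{b\xi_k}{1-\xi_k}B_k-\frac{b^2}{N^2}\widetilde GR_k\widetilde G,\label{dG}\\
D_{k+1}-D_k&=\alpha_kD_k+Y_k+O\bigl(\varphi^2(a_k+n^{-1})n^{-1}\bigr),\label{dD}\\
\cL(H_{k+1})-\cL(H_k)&=\tr\log(1+bR_k/N)+\log(1-\xi_k).\label{dL}
\end{align}
The logarithms in \eqref{dL} are given by their power series.
\end{lemma}

\begin{proof}
By \eqref{ld}, $|Z_k|\le2\varphi\psi_k$ and $|W_k|\le4\varphi a_k\psi_k$. Since $\widetilde R-R_k=-bR_k\widetilde R/N$, we have $|b\av{\widetilde R-R_k}|\le2\psi_k^2$. This gives \eqref{xi}.

The Schur complement of $H_{k+1}$ at the index $\f e$ is $-z-\f y^*\widetilde R\f y=(1-\xi_k)/b\ne0$. Hence $H_{k+1}$ is invertible and
\begin{equation}\label{schur}
G_{k+1}=\widetilde G-b\,\f e\f e^*+\frac b{1-\xi_k}B_k .
\end{equation}
Moreover $\E_kB_k=N^{-1}\widetilde GJ\widetilde G+\f e\f e^*$, and by \eqref{shift}
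\[
\widetilde G-G_k=-\frac bN\widetilde GJG_k=-\frac bN\widetilde GJ\widetilde G-\frac{b^2}{N^2}\widetilde GR_k\widetilde G .
\]
This proves \eqref{dG}. Taking $b/N$ times the trace of the upper left block of \eqref{dG}, we get
\[
D_{k+1}-D_k=W_k+\frac{\xi_k}{1-\xi_k}(\alpha_k+W_k)+O(a_k\psi_k^2)
=W_k+\alpha_k\xi_k+O\bigl(|\xi_kW_k|+|\alpha_k||\xi_k|^2+a_k\psi_k^2\bigr).
\]
Inserting \eqref{xi} gives \eqref{dD}.

For \eqref{dL}, join $H_k$ to $\widetilde H$ by the path $H_k+sbJ/N$, $s\in[0,1]$. Along it the determinant is multiplied by $\det(1+sbR_k/N)$. Then join $\widetilde H$ to $H_{k+1}$ by the path on which the new column is $\sqrt s\,\f y$ and the new diagonal entry is $(1-s)/b-sz$. Along it the determinant is multiplied by $1-s\xi_k$. All these matrices are invertible with nonpositive imaginary part, so \eqref{dL} follows from the continuity of $\cL$.
\end{proof}

\section{Propagation along the interpolation}\label{sec:prop}

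In this section $(z,\omega)$ is a deterministic admissible pair.

\subsection{Short times}
For a matrix $U$ with $M+N$ rows, we write $U''$ for its last $N$ rows.

\begin{lemma}\label{lem:block}
Let $n\ge\varphi^4$ and $\ell=k_1-k_0\le2n$. Let $U,V$ be deterministic matrices with $M+N$ rows, and $\Lambda_U,\Lambda_V$ deterministic numbers. With high probability the following holds for all $k\in(k_0,k_1]$. If every $l\in[k_0,k)$ is $n$-good and satisfies
\[
\|U^*G_lJ\|_2\le\Lambda_U\sqrt{N/n},\qquad \|JG_lV\|_2\le\Lambda_V\sqrt{N/n},
\]
then
\[
\|U^*(G_k-G_{k_0})V\|_2\le\frac{\varphi^4|b|}{\sqrt n}\Bigl(\sqrt{\ell/n}\,\Lambda_U\Lambda_V+\Lambda_U\|V''\|_2+\Lambda_V\|U''\|_2+\|U''\|_2\|V''\|_2\Bigr).
\]
\end{lemma}

\begin{proof}
Let $s_l=|U^*\f e_{l+1}|$ and $t_l=|V^*\f e_{l+1}|$, so that $\sum s_l^2\le\|U''\|_2^2$ and $\sum t_l^2\le\|V''\|_2^2$. By \eqref{shift} and \eqref{ld}, at step $l$ we have
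\[
|U^*\widetilde G\f y|\le2\varphi\Lambda_Un^{-1/2},\qquad |V^*\widetilde G^*\f y|\le2\varphi\Lambda_Vn^{-1/2},
\]
as well as the corresponding $L^p$ bounds. We sum the three terms of \eqref{dG} separately.

The term $\f e\f e^*$ cancels in $B_l-\E_lB_l$. Therefore $U^*(B_l-\E_lB_l)V$ has size
\[
C\bigl(\Lambda_U\Lambda_Vn^{-1}+(\Lambda_Ut_l+\Lambda_Vs_l)n^{-1/2}\bigr)
\]
in the Hilbert--Schmidt norm, and \eqref{mart} bounds the sum of the first terms as required. The second and third terms contribute at most
\[
C\varphi^3|b|n^{-1/2}(\Lambda_Un^{-1/2}+s_l)(\Lambda_Vn^{-1/2}+t_l)
\qquad\text{and}\qquad 4|b|\Lambda_U\Lambda_Vn^{-3/2}
\]
at step $l$. Summing these by Cauchy--Schwarz completes the proof.
\end{proof}

The next estimate does not require $z$ or $\omega$ to have a positive imaginary part.

\begin{proposition}\label{prop:short}
Let $n\ge\varphi^4$ and $\ell=k_1-k_0\le\varphi^{-10}n$. Let $\f v\in\C^{M+N}$ and $\Lambda\ge|\f v''|$ be deterministic. The following hold with high probability.
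\begin{itemize}
\item[(i)] If $k_0$ is $4n$-good, then every $k\in[k_0,k_1]$ is $n$-good.
\item[(ii)] If in addition $|JG_{k_0}\f v|$ and $|JG_{k_0}^*\f v|$ are at most $\Lambda\sqrt{N/n}$, then
$|\f v^*(G_{k_1}-G_{k_0})\f v|\le\varphi^{10}|b|n^{-1/2}\Lambda^2$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Suppose that all $l\in[k_0,k)$ are $n$-good. Then $H_k$ is invertible. Lemma \ref{lem:block} with $U=V=J$ and $\Lambda_U=\Lambda_V=\sqrt N/|b|$ gives $\psi_k\le\psi_{k_0}+\varphi^{-1}n^{-1/2}$. From \eqref{dD} and \eqref{mart}, with $a_l\le n^{-1/2}$, we get
\[
|D_k-D_{k_0}|\le C\varphi^2\ell n^{-3/2}+C\varphi\sqrt\ell\,n^{-1}\le\varphi^{-1}n^{-1/2}.
\]
So $k$ is $n$-good, and (i) follows by induction.

(ii) Suppose that $|JG_l\f v|\le\varphi^5\Lambda\sqrt{N/n}$ for $l\in[k_0,k)$. Lemma \ref{lem:block} with $U=J$ and $V=\f v$ gives $|J(G_k-G_{k_0})\f v|\le2\varphi^4\Lambda\sqrt{N/n}$. So the bound holds at $k$ too, and by induction on all of $[k_0,k_1]$. The same argument with $U=\f v$ and $V=J$ bounds $|JG_l^*\f v|$. Now apply Lemma \ref{lem:block} with $U=V=\f v$ and $\Lambda_U=\Lambda_V=\varphi^5\Lambda$.
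\end{proof}

\subsection{Long times}
Suppose now that $z\ne0$ and $h=\im\omega>0$. Set
\[
q=\frac{|b|}h,\qquad \beta=\frac{\im b}h\in[0,1],\qquad n_k=\frac{N\im\zeta_k}h=N-k\beta .
\]

\begin{proposition}\label{prop:long}
Suppose that $q\ge1$, and let $K\le N$ satisfy $n_K\ge\varphi^{10}q^2$. With high probability, every $k\le K$ is $(n_k/2)$-good and satisfies
\begin{equation}\label{Dbound}
|D_k|\le\varphi^3q/n_k .
\end{equation}
\end{proposition}

\begin{proof}
The Schur complement $R_k^{-1}=z^{-1}X_kX_k^*-\Sigma^{-1}-\zeta_k$ has imaginary part at most $-hn_k/N$. So $H_k$ is invertible, and \eqref{ward} and \eqref{imb} give
\begin{equation}\label{apriori}
a_k\le\frac q{n_k},\qquad \psi_k^2\le\frac{|b|^2\im\av{R_k}}{hn_k}\le\frac{\beta+q|D_k|}{n_k}.
\end{equation}
We have $D_0=0$. Suppose that \eqref{Dbound} holds at all times $l<k$. Then $q|D_l|\le\varphi^{-7}$ and $|D_l|\le\varphi^{-2}n_l^{-1/2}$. Hence $l$ is $(n_l/2)$-good, and $|\alpha_l|\le(\beta+\varphi^{-6})/n_l$.

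For $l<j\le k$ we have $n_l\ge\max(n_j,N-l)$. It follows that
\[
\sum_{l<j}n_l^{-1}\le2\log N,\qquad \sum_{l<j}n_l^{-2}\le Cn_j^{-1},\qquad \sum_{l<j}n_l^{-3}\le Cn_j^{-2}.
\]
In \eqref{dD}, $Y_l$ has size $Cqn_l^{-3/2}$ and the error term is $O(\varphi^2qn_l^{-2})$. Summing, we obtain
\[
|D_j|\le\sum_{l<j}|\alpha_l||D_l|+\frac{C\varphi^2q}{n_j}\qquad(j\le k).
\]
Since $1+\beta/n_j=n_{j-1}/n_j$, we have $\prod_{l<j<k}(1+|\alpha_j|)\le2n_l/n_k$. The discrete Gr\"onwall inequality therefore yields
\[
|D_k|\le\frac{C\varphi^2q}{n_k}+\sum_{l<k}\frac2{n_l}\,\frac{C\varphi^2q}{n_l}\,\frac{2n_l}{n_k}\le\frac{C\varphi^2q\log N}{n_k}.
\]
This proves \eqref{Dbound} at time $k$ and closes the induction.
\end{proof}

\section{Local laws above the microscopic scale}\label{sec:local}

\begin{proposition}\label{prop:local}
Fix $\tau\in(0,1)$. If $\cN(z)\ge N^\tau$, then \eqref{main} holds, and
\begin{equation}\label{logdet}
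\sum_j\log(\lambda_j-z)-N\int\log(x-z)\,\varrho(\dd x)\prec1 .
\end{equation}
\end{proposition}

\begin{proof}
Take $\omega=b=m(z)$ and $\epsilon\le\tau/100$. Then $h=\im m$, $q\ge1$, $\beta=1$ and $n_k=N-k$. Define
\[
n_*=N\theta=q^2\cN\ge\varphi^{100}q^2,\qquad \ell=\lceil\varphi^{-11}n_*\rceil,\qquad K=N-\ell .
\]
Note that $\Psi=|m|n_*^{-1/2}$, that $K=(1-o(1))N$, and that
\begin{equation}\label{qsmall}
\varphi^3q/\ell=o(n_*^{-1/2}).
\end{equation}
Proposition \ref{prop:long} applies with this $K$. By polarization it suffices to prove \eqref{main} for $\f v=\f w$ with $|\f v|_z=1$. Then $\im\f v^*\Pi\f v=h$ and $|\f v''|\le1$. All statements below hold with high probability.

\medskip\noindent\emph{Step 1: up to time $K$.}
We claim that for $k\le K$
\begin{equation}\label{step1}
|\f v^*(G_k-\Pi)\f v|\le\varphi^{10}\Psi,\qquad |JG_k\f v|^2\le\frac{2N}{n_k},\qquad |JG_k^*\f v|^2\le\frac{2N}{n_k}.
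\end{equation}
We have
\begin{equation}\label{imH}
-\im H_k\ge\frac{hn_k}NJ+\eta\sum_{\mu\le k}\f e_\mu\f e_\mu^* ,
\end{equation}
and $\varphi^{10}\Psi\le h$ by \eqref{ids}. So by \eqref{ward} the first bound of \eqref{step1} implies the other two. It is trivial at $k=0$.

Suppose that \eqref{step1} holds before time $k$. Split $[0,K)$ into the blocks $\{l:2^j\ell<n_l\le2^{j+1}\ell\}$, $j\ge0$. On the part of the $j$-th block before $k$, Lemma \ref{lem:block} applies with $n=2^{j-1}\ell$, $U=V=\f v$ and $\Lambda_U=\Lambda_V=1$. Summing over $j$ gives
\[
|\f v^*(G_k-\Pi)\f v|\le C\varphi^4|m|\ell^{-1/2}\le\varphi^{10}\Psi ,
\]
which proves \eqref{step1}.

\medskip\noindent\emph{Step 2: the time $K$ is $(n_*/2)$-good.}
By \eqref{Dbound} and \eqref{qsmall}, $|D_K|\le n_*^{-1/2}$. It remains to improve $\psi_K^2\le2/\ell$ to $\psi_K^2\le2/n_*$. We may assume that $\psi_K\ge n_*^{-1/2}$.

For $\mu\le K$ let $R^{(\mu)}=(R_K^{-1}-z^{-1}\f y_\mu\f y_\mu^*)^{-1}$, which is independent of $\f y_\mu$. Define $D^{(\mu)}$, $\psi^{(\mu)}$ and $a^{(\mu)}$ with $R^{(\mu)}$ in place of $R_K$. As in \eqref{apriori}, $a^{(\mu)}\le q/\ell$. Since $R_K-R^{(\mu)}$ has rank at most one, it follows that
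\[
|D^{(\mu)}-D_K|\le2q/\ell,\qquad |\psi^{(\mu)}-\psi_K|\le2q/\ell .
\]
Schur's formula gives
\[
JG_K\f e_\mu=-\frac m{1-\xi^{(\mu)}}R^{(\mu)}\f y_\mu,\qquad \xi^{(\mu)}=m\bigl(\f y_\mu^*R^{(\mu)}\f y_\mu-\av P\bigr).
\]
By \eqref{ld}, $|\xi^{(\mu)}|\le|D^{(\mu)}|+\varphi\psi^{(\mu)}=o(1)$. Applying \eqref{ld} to $(R^{(\mu)})^*R^{(\mu)}$, we also get
\[
|m|^2|R^{(\mu)}\f y_\mu|^2\ge N\psi^{(\mu)}\bigl(\psi^{(\mu)}-\varphi a^{(\mu)}\bigr).
\]
With \eqref{qsmall} we conclude that $|JG_K\f e_\mu|^2\ge(1-o(1))N\psi_K^2$ for all $\mu\le K$. Now use the second term of \eqref{imH} in \eqref{ward}, and then the last inequality of \eqref{apriori}:
\[
(1-o(1))\,\eta N^2\psi_K^2\le\eta\sum_{\mu\le K}|JG_K\f e_\mu|^2\le\im\tr R_K\le(1+o(1))\frac{Nh}{|m|^2}.
\]
Since $n_*=N\eta|m|^2/h$, this gives $\psi_K^2\le2/n_*$.

\medskip\noindent\emph{Step 3: from $K$ to $N$.}
By Step 2 and \eqref{step1}, Proposition \ref{prop:short} applies on $[K,N]$ with $n=n_*/8$ and $\Lambda=\varphi^6$. So all times in $[K,N]$ are $(n_*/8)$-good, and $|\f v^*(G_N-G_K)\f v|\le C\varphi^{22}\Psi$. As $\epsilon$ is arbitrary, this and \eqref{step1} prove \eqref{main}.

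\medskip\noindent\emph{Step 4: the determinant.}
Each $k<N$ is $\hat n_k$-good, where $\hat n_k=n_k/2$ for $k<K$ and $\hat n_k=n_*/8$ otherwise. Note that $\sum_k\hat n_k^{-1}\le C\log N$. Expanding \eqref{dL} and using \eqref{xi}, we find that $D_k$ cancels:
\[
\cL(H_{k+1})-\cL(H_k)=m\av P+D_k-\xi_k+O(\varphi^2/\hat n_k)=m\av P-Z_k+O(\varphi^2/\hat n_k).
\]
By \eqref{mart}, $\cL(H_N)-\cL(H_0)=Nm\av P+O(\varphi^3)$. On the other hand,
\begin{align*}
\cL(H_0)&=\cL(-\Sigma^{-1})+\sum_i\log(1+m\sigma_i)-N\log m,\\
\cL(H_N)&=\cL(-\Sigma^{-1})+\sum_j\log(\lambda_j-z).
\end{align*}
The second identity holds because both sides are continuous in $X$, have the same exponential, and agree at $X=0$. Comparing with \eqref{logpot} gives \eqref{logdet}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:below}]
Let $F$ be analytic on $\C_+$ with $\im F\ge0$. Then $|F'(z)|\le\im F(z)/\eta$, and $\eta\im F(E+\ii\eta)$ is nondecreasing in $\eta$. Integrating, we get $|F(z)-F(z_*)|\le(\eta_*/\eta)\im F(z_*)$. We apply this to $\f v^*G\f v$ and $\f v^*\Pi\f v$. By Proposition \ref{prop:local} and \eqref{ids}, at $z_*$ their imaginary parts and their difference are $\prec|\f v|_{z_*}^2\im m(z_*)$. Since $\eta_*\im m(z_*)=N^{\tau-1}$, the claim follows by polarization.
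\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count} (i)]
Fix $\tau\in(0,1)$, let $E>0$, and take $z=E+\ii\eta_\tau(E)$. We use Pleijel's inequality: for $x\in\R$,
\[
\Bigl|\pi\f 1(x\le E)+\im\log(x-z)+\eta\re\frac1{x-z}\Bigr|\le C\eta\im\frac1{x-z}.
\]
In terms of $t=(x-E)/\eta$, it is the elementary bound $|\pi\f 1(t\le0)-\operatorname{arccot}t+t/(1+t^2)|\le C/(1+t^2)$. Integrate it against $\sum_j\delta_{\lambda_j}$ and against $N\varrho$, and subtract. Applying Proposition \ref{prop:local} to $\f e_1,\dots,\f e_N$ gives $N\eta|m_N-m|\prec N\eta\Psi=N^{\tau/2}$. Together with \eqref{logdet}, this yields $\Delta(E)\prec N^\tau$. Since $\tau$ is arbitrary, $\Delta(E)\prec1$.

We apply this at all the points $\gamma_i$. Both terms of $\Delta$ are monotone, lie in $[0,M\wedge N]$ for $E\ge0$, and equal $N$ for $E<0$. Hence $\sup|\Delta|\le\max_i|\Delta(\gamma_i)|+1\prec1$. Finally, integration by parts gives, for every $z\in\C_+$,
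\[
N|m_N(z)-m(z)|=\Bigl|\int\frac{\Delta(x)}{(x-z)^2}\,\dd x\Bigr|\le\frac\pi\eta\sup|\Delta| .\qedhere
\]
\end{proof}

\section{Outside of the spectrum}\label{sec:out}

\subsection{Exact separation}
Let $E>0$ lie outside $\supp\varrho$, at distance $\kappa$ from it. In this subsection $z=E$, and $m$, $m'$ and $\theta=m^2/m'$ are evaluated at $E$. We regard $b$ and $\zeta_k$ as functions of $\omega$, and set $\theta_k=1-(1-\theta)k/N$.

\begin{lemma}\label{lem:koebe}
There is a universal $c>0$ such that $r=c\kappa m'$ satisfies $r\le|m|$ and the following. On the disc $|\omega-m|\le r$, the functions $P$ and $b$ are analytic, and
\[
|m|/2\le|b(\omega)|\le2|m|,\qquad |\zeta_k'(\omega)-\theta_k|\le\theta_k/10\quad(0\le k\le N).
\]
\end{lemma}

\begin{proof}
The function $m(\cdot)$ is injective on the open disc of radius $\kappa$ around $E$. By Koebe's quarter theorem, its image contains the open disc of radius $r_0=\kappa m'/4$ around $m$. So this disc contains no pole of $f$, and $|f-E|<\kappa$ on it. In particular $r_0\le|m|$. Also $|m|\le1/\kappa$.

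For $|\omega-m|\le r_0/4$, Schwarz's lemma gives $|f(\omega)-E|\le\kappa/4$, and thus $|\omega(f(\omega)-E)|\le5/16$. From
\[
b=\frac\omega{1+\omega(f(\omega)-E)},\qquad \zeta_N=\omega-b=\omega b\,(f(\omega)-E),
\]
we obtain the bounds on $|b|$, as well as $|\zeta_N|\le Cm^2\kappa\le C\theta r_0$ and $\zeta_N'(m)=m^2f'(m)=\theta$. By Cauchy's estimate, $|\zeta_N'-\theta|\le\theta/10$ on a disc whose radius is a small universal multiple of $r_0$. The claim for general $k$ follows from $\zeta_k=(1-k/N)\omega+(k/N)\zeta_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count} (ii)]
The claim is trivial for $E<0$. For $E=0$ it follows from the claim at $\frac12\dist(0,\supp\varrho)\in\f D_{\tau/2}$. So let $E>0$ and $\epsilon\le\tau/101$. Put $\nu_k=N\theta_k$. Since $N\kappa^2m'\ge N^\tau$, we have
\begin{equation}\label{nu}
\nu_k\ge N-k,\qquad \nu_k\ge N\theta\ge\varphi^{100}m^2/r^2\ge\varphi^{100}.
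\end{equation}
Define $k_0=0$ and $k_{j+1}=\min(N,k_j+\lfloor\varphi^{-23}\nu_{k_j}\rfloor)$. By \eqref{nu} this sequence reaches $N$ in at most $\varphi^{24}$ steps. For these $j$ let
\[
I_j=\{\omega\in\R:|\omega-m|\le r/2-j\varphi^{-25}r\}.
\]
The matrix $L_k=E^{-1}X_kX_k^*-\Sigma^{-1}$ is Hermitian, and $R_k(\omega)=(L_k-\zeta_k(\omega))^{-1}$. We prove by induction on $j$ that, with high probability,
\begin{equation}\label{gap}
L_{k_j}\text{ has no eigenvalue in the interval }\zeta_{k_j}(I_j).
\end{equation}
For $j=0$ this says that $P$ has no pole in $I_0$, which is part of Lemma \ref{lem:koebe}.

Assume \eqref{gap} for some $j$, and write $k=k_j$ and $\nu=\nu_k$. Let $\omega\in I_{j+1}$ belong to the grid $m+N^{-1}|m|\mathbb Z$. There are $O(N)$ such points, so a union bound over $\omega$ and $j$ is allowed. Set
\[
\hat\omega=\omega+\ii h,\qquad h=\varphi^6|m|\nu^{-1/2}\le\varphi^{-44}r .
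\]
By Lemma \ref{lem:koebe}, both $(E,\omega)$ and $(E,\hat\omega)$ are admissible. For the second pair we have $n_k\asymp\nu$ and $q\asymp\varphi^{-6}\nu^{1/2}$. So Proposition \ref{prop:long} applies, and gives
\[
\psi_k(\hat\omega)+|D_k(\hat\omega)|\le C\nu^{-1/2}.
\]

We now pass from $\hat\omega$ to $\omega$. By \eqref{gap}, the distance from $\zeta_k(\omega)$ to the spectrum of $L_k$ is at least $\frac12\theta_k\varphi^{-25}r$. This exceeds $|\zeta_k(\hat\omega)-\zeta_k(\omega)|$, which is at most $2\theta_kh$. By the spectral theorem, $\|R_k(\omega)\|_2\le2\|R_k(\hat\omega)\|_2$, so $\psi_k(\omega)\le C\nu^{-1/2}$. Moreover,
\begin{align*}
|\av{R_k(\omega)-R_k(\hat\omega)}|&\le\frac{2\theta_kh}N\|R_k(\omega)\|_2\|R_k(\hat\omega)\|_2\le\frac{Ch}{m^2},\\
|\av{P(\omega)-P(\hat\omega)}|&=\Bigl|\frac1{b(\omega)}-\frac1{b(\hat\omega)}\Bigr|\le\frac{Ch}{m^2},
\end{align*}
where we used $|b'|=|1-\zeta_N'|\le2$. Hence $|D_k(\omega)|\le C\varphi^6\nu^{-1/2}$.

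For the real pair $(E,\omega)$, the time $k_j$ is therefore $4n$-good with $n=\varphi^{-13}\nu$. By Proposition \ref{prop:short} (i), all times in $[k_j,k_{j+1}]$ are $n$-good. In particular $\|R_{k_{j+1}}(\omega)\|<N/(2|m|)$. So $L_{k_{j+1}}$ has no eigenvalue within $2|m|/N$ of $\zeta_{k_{j+1}}(\omega)$. Every point of $I_{j+1}$ is within $|m|/N$ of a grid point of $I_{j+1}$, and $|\zeta_{k_{j+1}}'|\le2$. This proves \eqref{gap} for $j+1$.

Taking $\omega=m$, we have also shown that every time is $\varphi^4$-good for the pair $(E,m)$. For this pair $H_k$ is Hermitian, and the right-hand side of \eqref{dL} is real. So $H_N$ and $H_0$ have the same number of negative eigenvalues:
\[
M+\#\{j:\lambda_j<E\}=\#\{i:1+m\sigma_i>0\}+N\f 1(m<0).
\]
Since $H_N$ is invertible, no $\lambda_j$ equals $E$. By \eqref{integer}, $\Delta(E)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $z\in\f D_\tau$, and fix $\delta\in(0,\tau/2)$. If $\cN(z)\ge N^\delta$, then \eqref{main} follows from Proposition \ref{prop:local}. Otherwise \eqref{ids} gives $\eta\le N^{-\tau/4}\dist(z,\supp\varrho)$, so that $\eta=o(\kappa)$ with $\kappa=\dist(E,\supp\varrho)$.

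Within distance $\kappa/2$ of $E$, the function $\Psi$ varies by at most a constant factor. Hence $E\pm\kappa/2\in\f D_{\tau/2}$. By Theorem \ref{thm:count} (ii), with high probability $|\lambda_j-E|\ge\kappa/2$ for all $j$. Also, there is a point $z_*=E+\ii\eta_*$ with $\eta<\eta_*<\kappa/2$ and $\cN(z_*)=N^\delta$. For $|x-E|\ge\kappa/2$ we have
\[
\Bigl|\frac1{x-z}-\frac1{x-z_*}\Bigr|\le2\im\frac1{x-z_*}.
\]
Using \eqref{spec}, we deduce that
\[
|\f v^*(G(z)-G(z_*))\f v|\le2\im\f v^*G(z_*)\f v,\qquad |m(z)-m(z_*)|\le2\im m(z_*).
\]
The second bound gives $|m(z)+\sigma_i^{-1}|\le3|m(z_*)+\sigma_i^{-1}|$, and so $|\f v|_{z_*}\le3|\f v|_z$. By the resolvent identity,
\[
|\f v^*(\Pi(z)-\Pi(z_*))\f v|\le|m(z)-m(z_*)|\,|\f v|_z|\f v|_{z_*}.
\]
Combining these bounds with Proposition \ref{prop:local} at $z_*$, we obtain
\[
\f v^*(G(z)-\Pi(z))\f v\prec|\f v|_z^2\im m(z_*)\le CN^{\delta/2}\Psi(z)|\f v|_z^2 .
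\]
As $\delta$ is arbitrary, \eqref{main} follows by polarization.

It remains to prove \eqref{mainN}. If $1-\theta\ge\varphi^{-11}$, it follows from \eqref{main} up to a factor $\varphi^6$. Otherwise take $\omega=m(z)$ and define $n$ by $4n=N/(1-\theta)$. By \eqref{ids} the time $0$ is $4n$-good, and $N\le\varphi^{-10}n$. For $\f v\in\C^N$ we have $JG_0\f v=JG_0^*\f v=0$. So Proposition \ref{prop:short} applies on $[0,N]$ with $\Lambda=|\f v|$, and gives
\[
|\f v^*(G-\Pi)\f v|\le2\varphi^{10}\sqrt{1-\theta}\,N^{-1/2}|m||\f v|^2\le2\varphi^{10}\sqrt{1-\theta}\,\Psi|\f v|^2 .
\]
As $\epsilon$ is arbitrary, the proof is complete.\qed

\section{Eigenvalue rigidity and delocalization}\label{sec:rig}

\begin{proof}[Proof of Theorem \ref{thm:rig}]
Let $\ell=\eta_\tau(\gamma_i)$, $K=N^{\tau/10}$ and $I=(\gamma_i,\gamma_i+\ell)$. If $N\varrho(I)\ge K$, then Theorem \ref{thm:count} (i) shows that, with high probability, fewer than $i$ eigenvalues exceed $\gamma_i+\ell$.

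Suppose that $N\varrho(I)<K$. By \eqref{integer}, $N\varrho((-\infty,\cdot))$ takes distinct integer values on distinct components of $\R\setminus\supp\varrho$. So at most $K+1$ components meet $I$, and they cut $I$ into at most $2K+3$ intervals. Hence $I$ contains an interval $[E-\ell',E+\ell']$, with $\ell'=\ell/(10K)$, that is either contained in $\supp\varrho$ or disjoint from it.

For real $x$ we have $|x-E-\ii\ell'|\le3|x-\gamma_i-\ii\ell|$. Therefore
\[
\cN(E+\ii\ell')\ge(30K)^{-2}N^\tau=cK^8 .
\]
Lemma \ref{lem:supp} now rules out the first alternative. So $\dist(E,\supp\varrho)\ge\ell'$, and the last display shows that $E\in\f D_{\tau/2}$. By Theorem \ref{thm:count} (ii), with high probability $\#\{j:\lambda_j>E\}=N\varrho((E,\infty))<i$.

In both cases $\lambda_i\le\gamma_i+\ell$. The same argument for $(\gamma_i-\ell,\gamma_i)$ shows that at least $i$ eigenvalues exceed $\gamma_i-\ell$.
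\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:deloc}]
By Theorem \ref{thm:rig}, \eqref{spec} and \eqref{main}, every deterministic $\f a\in\C^{M+N}$ satisfies
\[
|\f a^*\f u_i|^2\le2\eta_\tau(\gamma_i)\im\f a^*G(z_i)\f a\prec N^{\tau-1}|\f a|_{z_i}^2 ,
\]
where the first inequality holds with high probability. For the first claim take $\f a=(0,\f w)$ and use that $\tau$ is arbitrary. For the second take $\f a=(\Sigma^{-1/2}\f v,0)$.
\end{proof}

\appendix
\section{Properties of $\varrho$}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:log}]
We have $m\av{P(m)}=-1-zm$. So the derivative of the right-hand side of \eqref{logpot} is $Nm'(f(m)-z)-Nm=-Nm$, which is also the derivative of the left-hand side. Both sides equal $N\log(-z)+o(1)$ as $z\to\ii\infty$. This proves \eqref{logpot}. Taking imaginary parts and letting $z\to E$ gives \eqref{integer}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:supp}]
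Let $A=\cN(E+\ii\ell)$. Suppose that $A/K^3\to\infty$ along a sequence of examples; the symbol $o(\cdot)$ refers to this sequence. We shall find a point of $I$ outside $\supp\varrho$.

The interval $I$ contributes at most $K$ to $A$. Hence $\int_{\R\setminus I}|x-z|^{-2}\varrho(\dd x)\asymp A/(N\ell^2)$ whenever $|z-E|\le2\ell/3$. Put $\eta=\ell A^{-2/3}$. By averaging over $E'\in[E-\ell/2,E+\ell/2]$, we find a point $z=E'+\ii\eta$ with
\[
\int_I\frac{\varrho(\dd x)}{|x-z|^2}\le\frac{\pi K}{N\ell\eta}=o\Bigl(\frac A{N\ell^2}\Bigr).
\]
For $x\notin I$ we have $(x-z)^{-2}=(1+o(1))|x-z|^{-2}$. So at this point
\begin{equation}\label{far}
\cN(z)\asymp A^{-1/3}=o(1),\qquad m'(z)=(1+o(1))\frac{\im m(z)}\eta .
\end{equation}

We pass to the variable $w=-1/m(z)=u+\ii t$, for which $t=\eta/\theta$ and $\cN(z)=N\theta t^2/|w|^2$. With $\nu=N^{-1}\sum_i\sigma_i^2\delta_{\sigma_i}$, the equation $z=f(m)$ reads
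\[
z=F(w):=w+\av\Sigma+\int\frac{\nu(\dd\sigma)}{w-\sigma}.
\]
Its imaginary part gives $\int|w-\sigma|^{-2}\nu(\dd\sigma)=1-\theta$. Set $S=t^2\int|w-\sigma|^{-4}\nu(\dd\sigma)$. Then $\re F'(w)=\theta+2S$. On the other hand, \eqref{far} gives $F'(w)=m^2/m'=(1+o(1))\theta m^2/|m|^2$. Comparing the two, we find
\[
S=o(\theta),\qquad \im F'(w)=o(\theta),\qquad t=o(|w|).
\]

If $|u-\sigma_i|\le t$ for some $i$, then $\sigma_i\ge|w|/2$, and so $S\ge|w|^2/(16Nt^2)=\theta/(16\cN(z))$. This contradicts \eqref{far}. Thus $|u-\sigma_i|>t$ for all $i$, and consequently
\begin{align*}
F'(u)&=\theta-\int\frac{t^2\,\nu(\dd\sigma)}{(u-\sigma)^2|w-\sigma|^2}\ge\theta-2S>0,\\
F(u)-E'&=\int\frac{t^2\,\nu(\dd\sigma)}{(u-\sigma)|w-\sigma|^2}=\frac t2\im F'(w)+O(tS)=o(\eta).
\end{align*}
In particular $F(u)\in I$.

We conclude as in \cite{SC}. Since $F'(u)>0$, the function $F$ has a local inverse near $F(u)$ that is real on $\R$ and maps points of $\C_+$ into $\C_+$. By uniqueness of $m$, this inverse coincides with $-1/m(\cdot)$ at those points. As $u\ne0$, the function $m(\cdot)$ extends analytically across a real neighbourhood of $F(u)$ and is real on it. Hence $F(u)\notin\supp\varrho$, a contradiction.
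\end{proof}

\end{document}
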